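\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Rational curves on Calabi-Yau threefolds]{On a theorem of Diverio and Ferretti about rational curves on Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Diverio and Ferretti showed that a Calabi-Yau threefold with a non-zero nef non-ample divisor and second Betti number at least $5$ contains a rational curve. We give a short proof by counting sections. It needs no special divisor, and works as soon as the second Betti number is at least $2$.
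\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler threefold such that $K_X\simeq\mathcal O_X$ and $\pi_1(X)$ is finite. Such an $X$ is called a Calabi-Yau threefold, and it is expected to contain a rational curve.

Wilson \cite{Wil89} proved this for $b_2(X)>19$, and Heath-Brown and Wilson \cite{HBW92} for $b_2(X)>13$. By work of Peternell \cite{Pet91} and Oguiso \cite{Ogu93}, it also holds whenever some non-zero \emph{effective} divisor on $X$ fails to be ample. Oguiso asked for the same statement with ``nef'' in place of ``effective''.

\begin{conjecture}[Oguiso \cite{Ogu93}]\label{conj}
If a Calabi-Yau threefold has a non-zero nef divisor which is not ample, then it contains a rational curve.
\end{conjecture}

Diverio and Ferretti \cite{DF14} established the conjecture for $b_2(X)>4$, and Liu and Svaldi \cite{LS20} added the case $c_3(X)\ne0$. The whole conjecture would also follow from the general semiampleness theorem announced in \cite{OAI26a}, which we do not use.

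Our aim is a simple proof of the theorem of Diverio and Ferretti. The proof gives the following stronger statement.

\begin{theorem}\label{main}
Every Calabi-Yau threefold $X$ with $b_2(X)\ge2$ contains a rational curve.
\end{theorem}

Like \cite{DF14}, we start from the result of Peternell and Oguiso. From there, the proof in \cite{DF14} looks for a \emph{rational} nef class $N$ with $N^3=0$ and $c_2(X)\cdot N>0$. This means solving a cubic Diophantine equation. It takes a discussion of the factors and singularities of the cubic, lemmata on real quadrics and cubics, Meyer's theorem on quadratic forms, and an iterated tangent construction.

We allow $N$ to be irrational, so that there is no equation to solve and none of those steps is needed. If all non-zero effective divisors are ample, a count of sections shows that $c_2(X)\cdot M$ is negligible compared with $M^3$ for ample divisors $M$ of large volume (Section 2). The continued fraction of a single real number then gives ample divisors near the ray of $N$ for which this is false (Section 3). Section 4 records a consequence for hyperbolicity.

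The ingredients have well-known sources. Applying Riemann-Roch to integral classes near the cone $\{N^3=0\}$ goes back to \cite{Wil89,HBW92}. Lemma \ref{count} uses leading monomials as in the theory of Okounkov bodies \cite{LM09}. Lemma \ref{diff} is the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL95} (see also \cite{Nak05}), and we include its proof. Lemma \ref{point} follows the principle of Hwang and Keum \cite{HK03} that Seshadri constants which are small compared with the volume come from fibrations. Finally, estimates on $c_2$ by means of sections of high multiplicity also occur in a recent preprint of Xu \cite[\S7.4]{Xu26}. These may overlap with Proposition \ref{chern}, for which we claim no priority.

\subsection{Notation and conventions}

Curves and surfaces are closed, reduced and irreducible. Divisors have integer coefficients, while classes are elements of $NS(X)_\R$.

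A Calabi-Yau threefold $X$ has $H^1(X,\mathcal O_X)=H^2(X,\mathcal O_X)=0$. Hence it is projective and $NS(X)_\R=H^2(X,\R)$. We write $c_2$ for $c_2(X)$, and use the following standard facts.
\begin{itemize}
\item[(a)] Every divisor $M$ has $\chi(M)=M^3/6+c_2\cdot M/12$. If $M$ is ample, this number is $h^0(M)$ by Kodaira vanishing.
\item[(b)] If $H$ is ample, then $c_2\cdot H>0$. Indeed, $c_2$ is non-negative on the open cone of ample classes \cite{Miy87}, and it is non-zero because $X$ is not covered by a torus \cite{Kob87}.
\item[(c)] If $M$ and $S$ are ample divisors, then $M^2\cdot S\ge(M^3)^{2/3}(S^3)^{1/3}\ge(M^3)^{2/3}$ \cite[Theorem 1.6.1]{Laz04}.
\item[(d)] If $N$ is a nef divisor and $N^2\cdot H>0$ for an ample $H$, then $h^2(N)=0$ \cite[Example 4.3.7]{Laz04}.
\item[(e)] Let $M$ be an ample divisor, $y\in X$, and $s\ge4$ an integer. If $M\cdot C\ge s\mult_yC$ for all curves $C$, then $|M|$ separates $(s-4)$-jets at $y$ (see \cite{Dem92} or \cite[\S5.1]{Laz04}).
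\end{itemize}
The last two are applications of Kawamata-Viehweg vanishing, written here with $K_X=0$.

\section{Counting sections in the absence of rational curves}

Rational curves enter the proof only through the result on effective divisors recalled above.

\begin{theorem}[Peternell \cite{Pet91}, Oguiso \cite{Ogu93}]\label{PO}
If a Calabi-Yau threefold $X$ contains no rational curve, then
\begin{equation}\label{star}
\text{every non-zero effective divisor on $X$ is ample.}\tag{$*$}
\end{equation}
\end{theorem}

In this section we turn \eqref{star} into an inequality.

\begin{proposition}\label{chern}
Let $X$ be a Calabi-Yau threefold satisfying \eqref{star}. For every $\eta>0$ there is a constant $\gamma$ such that
$$
c_2\cdot M\le\eta\,M^3+\gamma
$$
for all ample divisors $M$.
\end{proposition}

The idea is that \eqref{star} forces a divisor $M$ of large volume to separate many jets. Its multiples then have many sections, and by Riemann-Roch this leaves little room for $c_2\cdot M$. We begin with two general lemmata.

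\begin{lemma}\label{count}
Let $M$ be a divisor on a smooth projective threefold, and let $k\ge1$. If $|M|$ separates $(3k-3)$-jets at some point, then
$$
h^0\bigl((k+1)M\bigr)\ge k^3\,h^0(M).
$$
\end{lemma}

\begin{proof}
Expand sections as power series in local coordinates $z$ at that point, and order monomials first by degree and then lexicographically. Let $v(\sigma)\in\N^3$ be the exponent of the least monomial of a non-zero section $\sigma$. Then $v$ is additive on products, and sections with distinct values of $v$ are linearly independent.

By Gaussian elimination, $H^0(M)$ has a basis $(\sigma_i)$ with distinct values $v(\sigma_i)$. For each $\beta\in\{0,\dots,k-1\}^3$, choose $\tau_\beta\in H^0(M)$ with $(3k-3)$-jet $z^\beta$. The sections $\sigma_i^k\tau_\beta$ of $(k+1)M$ have the pairwise distinct values $k\,v(\sigma_i)+\beta$.
\end{proof}

Given a divisor $M$, let $V_j(x)\subseteq H^0(M)$ be the space of sections vanishing to order at least $j$ at $x$, and let $Z_j(x)$ be their common zero set.

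\begin{lemma}[cf.\ \cite{EKL95}]\label{diff}
Let $M$ be a divisor on a projective manifold $X$, and let $s\ge1$. There is a dense Zariski open set $U\subseteq X$ such that, if $x\in U$ and $C\subseteq Z_s(x)$ is a curve through $x$, then
$$
V_{2s}(x)\subseteq V_s(y)\quad\text{for all }y\in C.
$$
\end{lemma}

\begin{proof}
Take $U$ affine and such that $V_s(t)$ and $V_{2s}(t)$ have constant dimension for $t\in U$. These spaces form vector bundles on $U$, so the set $\{(t,y)\in U\times X\mid y\in Z_s(t)\}$ is closed. Shrink $U$ so that each irreducible component of this set either contains the diagonal or misses it. A component $W$ containing $\{x\}\times C$ then contains the diagonal, so it dominates the second factor $X$.

Extend $\sigma\in V_{2s}(x)$ to an algebraic family $\sigma_t\in V_{2s}(t)$, $t\in U$, and put $F(t,y)=\sigma_t(y)$. Then $F$ vanishes to order at least $2s$ along the diagonal. For $|\alpha|<s$, the derivative $\partial_t^\alpha\sigma_t$ in any local coordinates on $U$ therefore belongs to $V_s(t)$. Thus $\partial_t^\alpha F$ vanishes on $W$.

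Since $W$ dominates $X$, a general point of $W$ lies on a local holomorphic graph $\{t=g(y)\}\subseteq W$. Near that point, Taylor's formula in $t$ gives $F=O(|t-g(y)|^s)$. So $F$ vanishes to order at least $s$ at a general point of $W$, hence at every point of $W$. Now set $t=x$.
\end{proof}

The next lemma is where \eqref{star} is used.

\begin{lemma}\label{point}
Let $X$ be a Calabi-Yau threefold satisfying \eqref{star}, let $s\ge1$ be an integer, and let $M$ be an ample divisor with $M^3\ge(2s+1)^6$. Then there is a point $y\in X$ such that $M\cdot C\ge s\mult_yC$ for all curves $C$.
\end{lemma}

\begin{proof}
First, \emph{no set $Z_{2s}(x)$ contains a surface.} Suppose that $S$ is such a surface, and put $n=(2s+1)^3$, so that $M^3\ge n^2$. Every section in $V_{2s}(x)$ vanishes on $S$, whence
$$
h^0(M)-h^0(M-S)\le\binom{2s+2}{3}<\frac n6.
$$
As $h^0(M)\ge n^2/6$, we get $h^0(M-S)>1$. By \eqref{star}, both $S$ and $M-S$ are ample. Now (a), (b) and (c) give the contradiction
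$$
n>M^3-(M-S)^3\ge M^2\cdot S\ge(M^3)^{2/3}>n.
$$

Call a curve $C$ \emph{exceptional at $y$} if $M\cdot C<s\mult_yC$. Such a curve lies in $Z_s(y)$, by B\'ezout's inequality. Call $C$ \emph{short} if $M\cdot C<s$, that is, if it is exceptional at all its points. Suppose that the lemma fails, so that every $y\in X$ has an exceptional curve $C_y$.

Let $U$ be as in Lemma \ref{diff}, and let $C$ be exceptional at a point $x\in U$. That lemma gives $Z_s(y)\subseteq Z_{2s}(x)$ for all $y\in C$. Since $Z_{2s}(x)$ contains no surface, only finitely many curves are exceptional at some point of $C$. In particular, one curve occurs as $C_y$ for infinitely many smooth points $y$ of $C$. This curve must be $C$ itself, so $C$ is short. We have shown that \emph{the short curves cover $U$, and a short curve meeting $U$ meets only finitely many short curves.}

It remains to find a curve and a surface which are disjoint. The short curves meeting $U$ have bounded degree, so they are parametrized by finitely many locally closed subvarieties of the Chow variety. As they cover $U$, one of these families $(\Gamma_b)_{b\in B}$ has $\dim B\ge2$. Its members are distinct, and each meets only finitely many others. In particular, only finitely many pass through any given point.

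Choose a one-dimensional subvariety $A\subset B$. The union of the $\Gamma_a$, $a\in A$, is constructible of dimension two. So it contains $S\setminus R$ for some surface $S$ and some closed set $R$ with $\dim R\le1$. The algebraic sets
$$
\{(a,b)\in A\times B\mid\Gamma_a\cap\Gamma_b\ne\emptyset\}
\quad\text{and}\quad
\{(y,b)\in R\times B\mid y\in\Gamma_b\}
$$
have finite fibers over $A$ and $R$ respectively, so they have dimension at most one. For $b$ outside their images in $B$, the curve $\Gamma_b$ misses $S$. Hence $S$ is not ample, contrary to \eqref{star}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chern}]
Let $k\ge2$, $s=3k+1$ and $d=(2s+1)^6$. If $M^3\ge d$, then $|M|$ separates $(3k-3)$-jets at some point, by Lemma \ref{point} and (e). Substituting (a) into Lemma \ref{count}, we obtain
$$
(k^3-k-1)\,c_2\cdot M\le2(3k^2+3k+1)\,M^3.
$$
Fix $k$ so large that this implies $c_2\cdot M\le\eta\,M^3$. If instead $M^3<d$, the same inequality for $dM$ gives $c_2\cdot M\le\eta\,d^2M^3<\eta\,d^3$. So we can take $\gamma=\eta\,d^3$.
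\end{proof}

\section{Approximation of the nef boundary}

We now test Proposition \ref{chern} on divisors close to one boundary ray of the nef cone. Everything takes place in a single rational plane of $NS(X)_\R$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ has no rational curve, so that \eqref{star} holds. Let $H$ be an ample divisor, and let $E$ be a divisor whose class is not proportional to $H$. The nef classes in the plane spanned by $E$ and $H$ form a cone with two boundary rays, one on each side of $H$. By (b), $c_2$ is positive on at least one of them. Changing the sign of $E$ if necessary, we get a nef non-ample class
$$
N=E+\theta H,\qquad\theta\in\R,\qquad c_2\cdot N>0.
$$
By \eqref{star}, the open cone of big classes lies in the nef cone, hence in the ample cone. So the nef class $N$ is not big, that is, $N^3=0$.

We claim that for infinitely many integers $q>0$ there is a divisor of the form
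$$
M=qN+\delta H,\qquad\text{with }0<\delta\le1\text{ and }q\delta\,N^2\cdot H\le N^2\cdot H.
$$
If $\theta$ is irrational, every second convergent $p/q$ of its continued fraction satisfies $0<p-q\theta<1/q$, and we take $M=qE+pH$. If $\theta$ is rational, we take $\delta=1$ and any $q$ such that $q\theta$ is an integer. This works because $N^2\cdot H=0$. Indeed, otherwise (a) and (d) would give $h^0(qN)\ge\chi(qN)=q\,c_2\cdot N/12>0$, and $N$ would be ample by \eqref{star}.

These divisors $M$ are ample, and
$$
M^3=3q^2\delta\,N^2\cdot H+3q\delta^2\,N\cdot H^2+\delta^3H^3\le q\,(N+H)^3.
$$
For any $\eta>0$, Proposition \ref{chern} therefore yields
$$
q\,c_2\cdot N\le c_2\cdot M\le\eta\,q\,(N+H)^3+\gamma.
$$
Divide by $q$, let $q\to\infty$, and then let $\eta\to0$. We find $c_2\cdot N\le0$, a contradiction.
\end{proof}

A nef divisor which is neither ample nor numerically trivial can exist only if $b_2(X)\ge2$. Thus we have:

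\begin{corollary}
Conjecture \ref{conj} holds. In particular, a Calabi-Yau threefold with $b_2(X)>4$ and a non-zero nef non-ample divisor contains a rational curve.
\end{corollary}

\begin{remark}
The Diophantine problem that we have avoided is somewhat delicate. Consider the irreducible cubic
$$
z(a-z)(2a-z)-a(u_1^2+u_2^2+u_3^2)=0.
$$
In the chart $a=1$, its part with $0\le z\le1$ bounds a convex body, and contains the smooth rational point $D=\{z=u=0\}$. The other rational points of the tangent section $z=0$ form the plane $a=z=0$. At each of them, the tangent section is that same plane counted three times. So the tangent construction of \cite{DF14}, started at $D$, never leaves the hyperplane $z=0$. For such a cubic that approach needs a further argument, for instance the unirationality theorem of \cite{Kol02}.
\end{remark}

\section{On hyperbolic threefolds}

Diverio and Ferretti were motivated by Kobayashi's conjecture that a hyperbolic projective manifold has ample canonical bundle. As explained in \cite[Section 4]{DF14}, in dimension three this amounts to excluding hyperbolic Calabi-Yau threefolds. Theorem \ref{main} excludes all those with $b_2(X)\ge2$.

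A proof of Kobayashi's conjecture in every dimension has been announced in \cite{OAI26b}. That statement provides entire curves on Calabi-Yau threefolds, which need not be rational. Our argument says nothing about rational curves when $b_2(X)=1$, since \eqref{star} is then automatic.

\end{document}
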